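\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\Car}{Car}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Hankel Operators with No Bounded Symbols]
{Hankel Operators with No Bounded Symbols\\
and the Failure of the Nehari Theorem\\
for Little Hankel Operators on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47B35, 42B30, 32A35}

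\begin{abstract}
Cotlar and Sadosky proved that a bounded big Hankel operator on $\T^d$,
$d>1$, need not have a bounded symbol. We extend their theorem to every
class of Hankel operators defined by a union of orthants other than a
half-space. In particular the Nehari theorem is false for little Hankel
operators: there are compact ones with no symbol in product BMO, or in
$L^p$ for any $p>2$. For little Hankel operators of degree or rank at
most $N$, the best constant in the Nehari inequality is shown to have
the exact order $(\log\log N)^{\lfloor d/2\rfloor/2}$, and we find the
critical exponent for the decay of singular numbers that forces a
bounded symbol. It follows that $H^1(\T^d)$ has no weak factorization,
that the iterated commutator with the Hilbert transforms does not
characterize product BMO, and that the Carleson measures for
$H^p(\D^2)$ depend on $p$.
\end{abstract}

\maketitle

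\section*{Introduction}

The subject of this paper is the existence of bounded symbols for
bounded Hankel operators on the torus $\T^d$. On the circle the matter
is settled by the Nehari theorem \cite{N}: such a symbol always exists,
and can be chosen with the same norm as the operator. Closely tied to
this fact are the factorization $H^1=H^2\cdot H^2$ and the description
of BMO by commutators with the Hilbert transform.

For $d>1$ one has to choose the range of the operator. The \emph{big}
Hankel operators map $H^2(\T^d)$ to its whole orthogonal complement,
and the \emph{little} ones map it to the functions that are antianalytic
in every variable. Other unions of orthants give intermediate classes.

Cotlar and Sadosky \cite[Theorem 2.1]{CS} discovered that the Nehari
theorem fails for big Hankel operators, although these always have
symbols in the product BMO of Chang and Fefferman \cite{ChF}. Explicit
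examples were then given by Bakonyi and Timotin \cite{BT} and by
Ferguson \cite{F}. A little Hankel operator has many more symbols, and
has a bounded one as soon as it has one in product BMO. Here the Nehari
theorem was expected to hold. Ferguson and Sadosky \cite{FS} showed that
boundedness implies a BMO condition on rectangles, and proofs of the
full statement were published by Ferguson and Lacey \cite{FL} for $d=2$
and by Lacey and Terwilleger \cite{LT} for $d>2$. An estimate used in
those proofs was later shown to be false; see Holmes, Treil and Volberg
\cite[Section 10]{HTV}. The statement itself has remained open since.
Bampouras and Perfekt \cite{BP}, for $d=2$, and Li and Wang \cite{LW},
for all $d$, recently proved it for operators in a Schatten class $S^p$,
$p<\infty$. In the other direction, Ortega-Cerd\`a and Seip \cite{OS}
had shown that the constant, if finite, grows at least exponentially
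with $d$.

We show that the constant is infinite already for $d=2$, so that the
characterizations stated in \cite{FL} and \cite{LT} are false. In
Section 1 we construct analytic polynomials $b_K$ on $\T^2$ such that
\[
|\langle fg,b_K\rangle|\le 70\|f\|_2\|g\|_2\quad(f,g\in H^2),\qquad
\|b_K\|_2^2\ge\tfrac12,\qquad \|b_K\|_1\le 3K^{-1/2}.
\]
The branching scheme behind them is that of Carleson's counterexample
\cite{C}, in the form explained by Tao \cite{Ta}. We run it with oblique
strips in place of rectangles. The nonzero frequencies of such strips
lie in the second and fourth quadrants, and the relevance of functions
of this kind to the gap in \cite{FL} is known from \cite{HTV} and
\cite{ADPP}. The new point is that the resulting weights satisfy an
imbedding inequality for \emph{all} analytic functions.

In Section 2 this leads to our main result, Theorem \ref{main}, which
contains the theorem of Cotlar and Sadosky as one case. Among the
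classes defined by unions of orthants, only those given by a half-space
satisfy the Nehari theorem. Moreover, unless the operators are big
Hankel in some group of variables, nothing can be said about the size of
their symbols beyond square integrability.

Sections 3 and 4 show that the examples are extremal. In Section 3 we
compare the Carleson conditions on rectangles and on open sets, for
finite families of rectangles. In Section 4 we deduce an estimate for
the best symbol of a little Hankel operator in terms of its singular
numbers. For operators of degree or rank at most $N$, the best constant
in the Nehari inequality turns out to be of order
\[
(\log\log N)^{\lfloor d/2\rfloor/2}.
\]
The same estimate gives the theorems of \cite{BP} and \cite{LW} with the
optimal dependence on $p$. It also replaces their polynomial decay of
the singular numbers $s_r$ by $s_r=O((\log\log r)^{-\theta})$, for any
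$\theta>\lfloor d/2\rfloor/2$, and this threshold cannot be lowered.

Section 5 contains the consequences for weak factorization, commutators
and Carleson measures.

\subsection*{Basic Notations}

Integrals over $\T^d$ are taken with respect to normalized Lebesgue
measure, also written $|\cdot|$, and $z_j=e^{ix_j}$. When $d=2$ the
variables are $(x,y)$ and the frequencies are $(m,n)$. Constants $C$ and
$c$, and those implicit in $\asymp$, depend only on $d$. We set
$\kappa=\lfloor d/2\rfloor$.

For $\Lambda\subset\Z^d$, $P_\Lambda$ is the orthogonal projector onto
the functions with spectrum in $\Lambda$. We write $P$ for the projector
onto $H^2=H^2(\T^d)$, $P_j$ for $P_{\{n_j\ge0\}}$ and $P_{-j}$ for
$P_{\{n_j<0\}}$. The analytic polynomials form the class $\mathcal P_+$.
Product BMO is the sum of the spaces $(\prod_{j\in A}P_j)L^\infty$,
$A\subset\{1,\dots,d\}$, and so lies in $L^p$ for all $p<\infty$.

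For $b\in H^2$, $H_b$ is the operator on $H^2$ with matrix
$(\hat b(n+n'))_{n,n'\in\Z_+^d}$, so that
\[
\|H_b\|=\sup\{|\langle fg,b\rangle|:\ f,g\in\mathcal P_+,\
\|f\|_2=\|g\|_2=1\}.
\]
A \emph{symbol} of $H_b$ is a function $\psi\in L^2$ with $P\psi=b$. By
the Hahn--Banach theorem, the least $L^\infty$ norm of a symbol is
\[
\|b\|_*:=\sup\{|\langle f,b\rangle|:\ f\in\mathcal P_+,\ \|f\|_1\le1\}.
\]

\section{An Imbedding Inequality and a Family of Polynomials}

On the circle $\|b\|_*=\|H_b\|$, and therefore
$\|b\|_2^2\le\|H_b\|\,\|b\|_1$. In this section we show that no
inequality of this form holds in $\T^2$.

Fix an integer $K\ge2$, and put $D=4K^4$ and $q=10D$. Let $\chi$ be the
Fej\'er mean of degree $D$ of the indicator of $[0,\pi]$. Then
$0\le\chi\le1$ and $\int\chi=\frac12$. By Parseval's identity,
\[
\frac12-\int\chi^2\le\sum_{k\ne0}\frac{\min(1,2|k|/D)}{\pi^2k^2}
\le\frac{2\sqrt2}{\pi^2\sqrt D}\sum_{k\ge1}k^{-3/2}\le\frac1{2K^2},
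\]
and hence
\begin{equation}\label{chi}
1-\frac1K\le\Bigl(2\int\chi^2\Bigr)^K\le1.
\end{equation}

Consider the tree of words $v$ in the letters $0,1$, of length
$|v|\le K$. We write $u\preceq v$ if $u$ is a prefix of $v$, and $v'$
for the parent of $v\neq\emptyset$. The letter $\ell$ always denotes a
leaf, that is, one of the $2^K$ words of length $K$.

List all the words in lexicographic order, with $0$ before $1$ and each
word before its extensions, and assign to them in turn the numbers
$m_v=1,q,q^2,\dots$. Define $n_v$ in the same way, but with $1$ before
$0$. Thus the $m_v$ are distinct powers of $q$, so are the $n_v$, and
$m_v\ge qm_{v'}$, $n_v\ge qn_{v'}$. Set
\[
\chi_v(x,y)=\chi(m_vx-n_vy),\qquad
X_v=\prod_{\emptyset\ne u\preceq v}\chi_u,\qquad X_\emptyset=1.
\]
Then $0\le X_v\le1$, and the frequencies of $X_v$ satisfy
\begin{equation}\label{spec}
|m|<2Dm_v,\qquad |n|<2Dn_v.
\end{equation}
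A relation $\sum k_vm_v=0$ with integers $|k_v|\le2D<q$ forces all the
$k_v$ to vanish, and likewise for the $n_v$. Consequently, for any
exponents $e_v\in\{0,1,2\}$, and whatever the value of the other
variable,
\begin{equation}\label{indep}
\int\prod_v\chi_v^{e_v}\,dx=\int\prod_v\chi_v^{e_v}\,dy
=\prod_v\int\chi^{e_v}.
\end{equation}

In particular $W=\sum_\ell X_\ell$ has integral $1$. As in Carleson's
example, most of its mass lies on a small set.

\begin{lemma}\label{small}
$\int W^{1/2}\le3K^{-1/2}$.
\end{lemma}

\begin{proof}
Regard $(x,y)$ as a random point of $\T^2$, and let $U_v$,
$v\ne\emptyset$, be uniform on $[0,1]$, independent of each other and of
$(x,y)$. Let $\eta_v$ be the indicator of $\{U_v<\chi_v(x,y)\}$. By
\eqref{indep}, the product of any $k$ of the $\eta_v$ has mean $2^{-k}$,
so they are independent fair Bernoulli variables. Put
$Y_\ell=\prod_{\emptyset\ne v\preceq\ell}\eta_v$, and let $\Omega$ be
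the event that $Y_\ell=1$ for some $\ell$. Its probability is $\pi_K$,
where
\[
\pi_0=1,\qquad \pi_{k+1}=1-(1-\pi_k/2)^2=\pi_k-\pi_k^2/4.
\]
Since $1/\pi_{k+1}\ge1/\pi_k+1/4$, we have $\pi_K\le4/K$. The
conditional mean of $Y_\ell$ given $(x,y)$ is $X_\ell$, so \eqref{indep}
and \eqref{chi} give
\[
\E(W1_{\Omega^c})\le\sum_\ell\E\,X_\ell(1-Y_\ell)
=1-\Bigl(2\int\chi^2\Bigr)^K\le\frac1K.
\]
The Cauchy--Schwarz inequality on $\Omega$ and on $\Omega^c$ yields
$\E W^{1/2}\le\pi_K^{1/2}+K^{-1/2}$.
\end{proof}

Let $Q_v=[0,5Dm_v]\times[0,5Dn_v]$ and $\Pi_v=P_{Q_v}$.

\begin{proposition}[Imbedding inequality]\label{imbed}
For every $f\in H^2(\T^2)$,
\[
\sum_\ell\int X_\ell\,|\Pi_\ell f|^2\le70\,\|f\|_2^2.
\]
\end{proposition}

\begin{proof}
Put $\Delta_v=\Pi_v-\Pi_{v'}$ and $\Delta_\emptyset=\Pi_\emptyset$.

\smallskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{step1}
\sum_\ell\int X_\ell|\Pi_\ell f|^2\le
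\sum_v\int X_v|\Delta_vf|^2+2\|f\|_2^2.
\end{equation}
Let $v$ be a child of $u$. We expand $\int X_v|\Pi_vf|^2$ using
$X_v=\chi_vX_u$ and $\Pi_v=\Pi_u+\Delta_v$. The frequencies of
$\chi_v-\frac12$ have the form $(km_v,-kn_v)$ with $k\ne0$. By
\eqref{spec}, those of $X_u|\Pi_uf|^2$ and of $X_u\Pi_uf$ satisfy
\[
|m|<7Dm_u<m_v,\qquad |n|<7Dn_u<n_v.
\]
It follows first that
\[
\int X_v|\Pi_uf|^2=\frac12\int X_u|\Pi_uf|^2.
\]
It follows also that \emph{every frequency of
$(\chi_v-\frac12)X_u\Pi_uf$ has a negative coordinate}. This function is
therefore orthogonal to $\Delta_vf\in H^2$, and
\begin{equation}\label{cross}
2\int X_v\,\Pi_uf\,\overline{\Delta_vf}
=\int X_u\,\Pi_uf\,\overline{\Delta_vf}.
\end{equation}
If a point of $Q_u$ and a point of $Q_v\setminus Q_u$ differ by a
frequency of $X_u$, then by \eqref{spec} both belong to
\[
B_u=\{3Dm_u<m<7Dm_u\}\cup\{3Dn_u<n<7Dn_u\}.
\]
So $f$ may be replaced by $P_{B_u}f$ on the right of \eqref{cross},
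whose modulus is then at most
$\|\Pi_uP_{B_u}f\|_2\|\Delta_vP_{B_u}f\|_2\le\frac12\|P_{B_u}f\|_2^2$.
Altogether,
\[
\int X_v|\Pi_vf|^2\le\frac12\int X_u|\Pi_uf|^2
+\int X_v|\Delta_vf|^2+\frac12\|P_{B_u}f\|_2^2.
\]
Each $u$ other than a leaf has two children, so the sum over
$v\ne\emptyset$ telescopes. Each frequency lies in at most two of the
sets $B_u$, and \eqref{step1} follows.

\smallskip\noindent\emph{Step 2.} Let $I_v=(5Dm_{v'},5Dm_v]$ and
$J_v=(5Dn_{v'},5Dn_v]$, with $I_\emptyset=J_\emptyset=[0,5D]$, and write
$f_{v,u}=P_{I_v\times J_u}f$. Then
\begin{equation}\label{split}
\Delta_vf=f_{v,v}+\sum_{u\prec v}(f_{v,u}+f_{u,v}).
\end{equation}
Suppose that $u\preceq v$ and $|v|-|u|=r$. We have
$X_v\le\prod_{u\prec w\preceq v}\chi_w$. As a function of $y$, this
product has mean $2^{-r}$ by \eqref{indep}, and its frequencies are
multiples of $qn_u$. The $y$-frequencies of $|f_{v,u}|^2$ have modulus
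at most $5Dn_u<qn_u$. Integrating first in $y$, we obtain
\begin{equation}\label{decay}
\int X_v|f_{v,u}|^2\le2^{-r}\|f_{v,u}\|_2^2.
\end{equation}

Next, for fixed $r$, a frequency $(m,n)$ lies in $I_v\times J_u$ for at
most two such pairs $(u,v)$. To see this, suppose there is at least one.
Let $a$ be the word with the least $m_a$ such that $m\le5Dm_a$, and let
$\tilde a$ be the word with the least $n_{\tilde a}$ such that
$n\le5Dn_{\tilde a}$. By the definition of the two orders,
\begin{align*}
m\in I_v&\iff a=v,\ \text{ or }\ v=v'1\text{ and }a\succeq v'0,\\
n\in J_u&\iff \tilde a=u,\ \text{ or }\ u=u'0\text{ and }
\tilde a\succeq u'1.
\end{align*}
If $r=0$, then $u=v$ must be $a$ or $\tilde a$. If $r\ge1$, then
$a\succeq v'\succeq u$. Hence either $\tilde a\preceq a$ and
$u=\tilde a$, or $a$ and $\tilde a$ are incomparable and $u$ is their
longest common prefix followed by $0$. So $u$ is determined by $(m,n)$.
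Then so is $v'$, the prefix of $a$ of length $|u|+r-1$, and two choices
remain for $v$.

Thus the sum of \eqref{decay} over all pairs with a given $r$ is at most
$2^{1-r}\|f\|_2^2$. The same holds for $f_{u,v}$, on exchanging $x$ with
$y$ and $0$ with $1$. By \eqref{split} and Minkowski's inequality,
\[
\Bigl(\sum_v\int X_v|\Delta_vf|^2\Bigr)^{1/2}
\le\sqrt2\Bigl(1+2\sum_{r\ge1}2^{-r/2}\Bigr)\|f\|_2
=(4+3\sqrt2)\|f\|_2.
\]
Since $(4+3\sqrt2)^2<68$, the proposition follows from \eqref{step1}.
\end{proof}

\begin{theorem}\label{poly}
For every $K\ge2$ there is an analytic polynomial $b_K$ on $\T^2$, with
spectrum in $[K,N_K]^2$, where $N_K=(40K^4)^{2^{K+1}}$, such that
\[
\|H_{b_K}\|\le70,\qquad \tfrac12\le\|b_K\|_2^2\le1,\qquad
\|b_K\|_1\le3K^{-1/2}.
\]
In particular, $\|b_K\|_*\ge\|b_K\|_2^2/\|b_K\|_1\ge\sqrt K/6$.
\end{theorem}

\begin{proof}
For signs $\varepsilon_\ell=\pm1$, let
\begin{equation}\label{defb}
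b_K=\sum_\ell\varepsilon_\ell\beta_\ell,\qquad
\beta_\ell=z_1^{3Dm_\ell}z_2^{3Dn_\ell}X_\ell.
\end{equation}
By \eqref{spec}, the spectrum of $\beta_\ell$ lies in
$(Dm_\ell,5Dm_\ell)\times(Dn_\ell,5Dn_\ell)$. These rectangles are
disjoint, and they lie in $[K,N_K]^2$ because the tree has $2^{K+1}-1$
vertices. Thus $\|b_K\|_2^2=\sum_\ell\int X_\ell^2=(2\int\chi^2)^K$,
which is between $\frac12$ and $1$.

The average of $\|b_K\|_1$ over all choices of signs is at most
$\int(\sum_\ell X_\ell^2)^{1/2}\le\int W^{1/2}$. By Lemma \ref{small},
we can fix the signs so that $\|b_K\|_1\le3K^{-1/2}$.

Finally, let $f,g\in\mathcal P_+$. If two points of $\Z_+^2$ have their
sum in $Q_\ell$, then both are in $Q_\ell$. Hence
$\langle fg,\beta_\ell\rangle=
\langle\Pi_\ell f\cdot\Pi_\ell g,\beta_\ell\rangle$. The Cauchy--Schwarz
inequality and Proposition \ref{imbed} give
\[
|\langle fg,b_K\rangle|\le\sum_\ell\int X_\ell\,|\Pi_\ell f|\,
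|\Pi_\ell g|\le70\|f\|_2\|g\|_2.\qedhere
\]
\end{proof}

\begin{remark}
The minus sign in $\chi(m_vx-n_vy)$ is used only in \eqref{cross}, and
it is through this identity that the argument distinguishes analytic
from biharmonic functions. The opposite orders of the $m_v$ and the
$n_v$ are used only in Step 2.
\end{remark}

\section{Bounded Hankel Operators and the Size of Their Symbols}

On the circle there is a single class of Hankel operators. In $\T^d$
there is one for each nonempty proper union of orthants that is
invariant under the backward shifts. These sets can be listed as
follows.

\begin{definition}
Let $\mathcal A$ be a nonempty family of nonempty subsets of
$\{1,\dots,d\}$, none of which contains another, and let
\[
\Lambda=\bigcup_{A\in\mathcal A}
\{n\in\Z^d:\ n_j<0\text{ for all }j\in A\}.
\]
The \emph{Hankel operator of class $\mathcal A$} with symbol
$\phi\in L^2(\T^d)$ is given by $\Gamma_\phi f=P_\Lambda(\phi f)$, for
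$f\in\mathcal P_+$. It is called \emph{big} if $\mathcal A$ consists of
all the singletons, and \emph{little} if
$\mathcal A=\{\{1,\dots,d\}\}$.
\end{definition}

The symbols of $\Gamma_\phi$ are the functions $\psi\in L^2$ with
$P_\Lambda\psi=P_\Lambda\phi$. The little Hankel operator with symbol
$\bar z_1\cdots\bar z_d\,b(\bar z)$ has the same matrix as $H_b$, and
the map $\psi\mapsto\bar z_1\cdots\bar z_d\,\psi(\bar z)$ matches their
symbols, so we identify the two. For big Hankel operators we have the
theorem of Cotlar and Sadosky.

\begin{quoted}[{\cite[Theorem 2.1]{CS}}]\label{thmA}
Some bounded big Hankel operator on $H^2(\T^2)$ admits no symbol in
$L^\infty(\T^2)$.
\end{quoted}

The next theorem treats all classes. Parts (a) and (b) are simple
consequences of \cite{N} and \cite{CS}, and part (c) is new.

\begin{theorem}\label{main}
For the Hankel operators of class $\mathcal A$ on $\T^d$, one of the
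following three cases occurs.
\begin{enumerate}
\item[\normalfont(a)] If $\mathcal A$ consists of one singleton, every
bounded operator has a bounded symbol.
\item[\normalfont(b)] If $\mathcal A$ consists of two or more
singletons, every bounded operator has a symbol in product {\rm BMO},
but some have no bounded symbol.
\item[\normalfont(c)] Suppose that some member of $\mathcal A$ has more
than one element. Let $\Phi\ge0$ be a continuous function on
$[0,\infty)$ with $\Phi(t)/t^2\to\infty$ as $t\to\infty$. Then there is
a bounded operator all of whose symbols $\psi$ satisfy
\[
\int_{\T^d}\Phi(|\psi|)=\infty.
\]
For the class of little Hankel operators it can be taken compact.
\end{enumerate}
In particular, for every $d>1$ there is a compact little Hankel operator
with no symbol in $\bigcup_{p>2}L^p$, and so none in $L^\infty$ or in
product {\rm BMO}.
\end{theorem}

\begin{proof}
(a) Let $\Lambda=\{n_1<0\}$. We have
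$|\langle\phi f,g\rangle|\le\|\Gamma_\phi\|\,\|f\|_2\|g\|_2$ for
$f\in\mathcal P_+$ and bounded $g$ with spectrum in $\Lambda$.
Multiplying $f$ and $g$ by the same monomial in $\bar z_2,\dots,\bar z_d$
and passing to the limit, we extend this to all $f\in P_1L^2$. Let $F$
be a trigonometric polynomial with spectrum in $\{n_1>0\}$. Write
$F=f\bar g$, where $f$ is outer in $z_1$ with modulus
$(|F|+\epsilon)^{1/2}$. Letting $\epsilon\to0$ gives
$|\int\phi F|\le\|\Gamma_\phi\|\,\|F\|_1$, and the Hahn--Banach theorem
provides a bounded symbol.

\smallskip\noindent
(b) Let $\mathcal A=\{\{1\},\dots,\{k\}\}$, $k\ge2$. By (a), applied to
$P_{-j}\Gamma_\phi$, there are $\varphi_j\in L^\infty$ with
$P_{-j}\phi=P_{-j}\varphi_j$. So the symbol
$P_\Lambda\phi=\sum_{j\le k}P_1\cdots P_{j-1}P_{-j}\varphi_j$ is in
product BMO. Now let $\phi(z_1,z_2)$ be a symbol of the operator in
Theorem \ref{thmA}. In $\T^d$, $\Gamma_\phi$ is the tensor product of
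that operator with an identity, so it is bounded. A bounded symbol for
it, integrated in $z_3,\dots,z_d$, would be a bounded symbol for the
operator in Theorem \ref{thmA}.

\smallskip\noindent
(c) We may assume that $\{1,2\}\subset A\in\mathcal A$. Choose $T_k$ so
that $t^2\le16^{-k}\Phi(t)$ for $t>T_k$. Then choose $K_k$ increasing so
fast that the polynomials $b_{K_k}$ of Theorem \ref{poly} have disjoint
spectra and $T_k\|b_{K_k}\|_1\le4^{-k}$. Put
\[
\phi_k=b_{K_k}(\bar z_1,\bar z_2)\prod_{j\in A}\bar z_j,\qquad
\phi=\sum_{k\ge1}2^{-k}\phi_k.
\]
For $f\in\mathcal P_+$, the function $\phi_kf$ is analytic in the
variables outside $A$, and every other member of $\mathcal A$ contains
such a variable. Hence
$\Gamma_{\phi_k}f=(\prod_{j\in A}P_{-j})(\phi_kf)$. So $\Gamma_{\phi_k}$
is the tensor product of $H_{b_{K_k}}$, of operators of rank one and
norm one in the variables of $A\setminus\{1,2\}$, and of the identity in
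the variables outside $A$. It follows that $\|\Gamma_\phi\|\le70$. If
$A=\{1,\dots,d\}$, each $\Gamma_{\phi_k}$ has finite rank, and
$\Gamma_\phi$ is compact.

Let $\psi$ be any symbol of $\Gamma_\phi$. The $\phi_k$ have disjoint
spectra contained in $\Lambda$, so
$\langle\psi,\phi_k\rangle=2^{-k}\|\phi_k\|_2^2\ge2^{-k-1}$. On the
other hand,
\[
|\langle\psi,\phi_k\rangle|\le T_k\|\phi_k\|_1+
\Bigl(\int_{|\psi|>T_k}|\psi|^2\Bigr)^{1/2}
\le4^{-k}+4^{-k}\Bigl(\int\Phi(|\psi|)\Bigr)^{1/2}.
\]
As $k$ is arbitrary, $\int\Phi(|\psi|)=\infty$. For the last assertion,
take $\Phi(t)=t^2\log(e+t)$.
\end{proof}

Part (c) cannot be improved, since $\Gamma_\phi1$ is always a symbol in
$L^2$.

\section{Carleson Conditions on Rectangles and on Open Sets}

In one variable, a Carleson condition on intervals implies the same
condition on open sets. This fails for $d>1$ \cite{C}. Here we show that
the loss is very small when only finitely many rectangles are involved.

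Fix a translate of the standard dyadic grid of $\T^d$. A dyadic
rectangle $R=I_1\times\dots\times I_d$ has \emph{generation}
$t\in\Z_+^d$ if $|I_j|=2^{-t_j}$ for all $j$. We write $E^j_k$ for the
operator that averages in $x_j$ over the arcs of generation $k$. For a
dyadic arc $I\ne\T$, let $\Delta_I$ be the projector onto the Haar
function $h_I$, and let $\Delta_\T$ be the projector onto the span of
$1$ and $h_\T$. The projectors
$\Delta_R=\Delta_{I_1}\otimes\dots\otimes\Delta_{I_d}$ are mutually
orthogonal and add up to the identity. The square function of $f\in L^2$
is
\[
\mathcal Sf=\Bigl(\sum_R\|\Delta_Rf\|_2^2\,\frac{1_R}{|R|}\Bigr)^{1/2}.
\]
For a family $\mu=(\mu_R)$ of nonnegative numbers, set
\[
\mu[\Omega]=\frac1{|\Omega|}\sum_{R\subset\Omega}\mu_R,\qquad
\Rec(\mu)=\sup_S\mu[S],\qquad \Car(\mu)=\sup_\Omega\mu[\Omega],
\]
where $S$ runs over the dyadic rectangles and $\Omega$ over their
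unions. To $b\in H^2$ we associate the family
$\mu^b_R=\|\Delta_Rb\|_2^2$.

We use two one-variable results of B. Davis.

\begin{quoted}[\cite{D1}, \cite{D2}]\label{thmB}
Let $d=1$. Then $\|g\|_1\le C\|\mathcal Sg\|_1$ for all $g\in L^2(\T)$.
If $f\in H^2(\T)$, the average of $\|\mathcal Sf\|_1$ over all
translates of the grid is at most $C\|f\|_1$.
\end{quoted}

The following form of the Chang--Fefferman duality is known
(\cite{ChF}, \cite{Tr}); we include the short proof.

\begin{lemma}\label{dual}
For $b\in H^2(\T^d)$ we have $\|b\|_*^2\le C\sup\Car(\mu^b)$, the
supremum being over all translates of the grid.
\end{lemma}

\begin{proof}
In one variable, let $T_\varepsilon$ multiply the coefficients in the
basis $\{1\}\cup\{h_I\}$ by prescribed signs. By Theorem \ref{thmB}, for
analytic $f$ the average of $\|T_\varepsilon f\|_1$ over the grids is at
most $C\|f\|_1$. Now let $f\in\mathcal P_+$ in $\T^d$. An operator
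acting in one variable preserves analyticity in the others, so the same
bound holds for $T_{\varepsilon_1}\otimes\dots\otimes T_{\varepsilon_d}$.
Averaging over the signs with the $d$-fold Khintchine inequality, we
find a grid for which $\|\mathcal Sf\|_1\le C\|f\|_1$.

For $k\in\Z$ let $\Omega_k=\{\mathcal Sf>2^k\}$, and let $\mathcal R_k$
consist of the rectangles with
$|R\cap\Omega_k|>|R|/2\ge|R\cap\Omega_{k+1}|$. Each $R$ with
$\Delta_Rf\ne0$ is in one of these families. By the strong maximal
theorem in $L^2$, the union $\Omega_k'$ of $\mathcal R_k$ has measure at
most $C|\Omega_k|$. Therefore
\[
\sum_{R\in\mathcal R_k}\|\Delta_Rf\|_2^2
\le2\int_{\Omega_k'\setminus\Omega_{k+1}}(\mathcal Sf)^2
\le C4^k|\Omega_k|,\qquad
\sum_{R\in\mathcal R_k}\mu^b_R\le C\Car(\mu^b)|\Omega_k|.
\]
By the Cauchy--Schwarz inequality,
\[
|\langle f,b\rangle|\le C\Car(\mu^b)^{1/2}\sum_k2^k|\Omega_k|
\le C\Car(\mu^b)^{1/2}\|f\|_1.\qedhere
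\]
\end{proof}

\begin{proposition}\label{count}
If $\mu$ is supported on at most $M$ rectangles, $M\ge16$, then
\[
\Car(\mu)\le C(\log\log M)^{\kappa}\Rec(\mu).
\]
\end{proposition}

\begin{proof}
Assume that $\Rec(\mu)\le1$. Let $w_t$ be the sum of $\mu_R1_R/|R|$ over
the rectangles of generation $t$, so that $0\le w_t\le1$, and let
$Z=\sum_tw_t$. It is enough to prove that
\begin{equation}\label{second}
\int Z^2\le C(\log\log M)^\kappa\int Z.
\end{equation}
Indeed, we may apply this to the restriction of $\mu$ to the rectangles
contained in $\Omega$, for which $(\int Z)^2\le|\Omega|\int Z^2$. Put
$L=\lceil2\log_2M\rceil$ and $p=\log L>1$.

\smallskip\noindent\emph{Step 1.} Suppose that all the generations that
occur lie in a cube $G\subset\Z_+^d$ with $L^d$ points. For
$A\subset\{1,\dots,d\}$ and $s\in G$ define
\[
V_{A,s}=\Bigl(\prod_{j\notin A}E^j_{s_j}\Bigr)
\sum\{w_t:\ t_j\ge s_j\text{ for all }j\notin A\}.
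\]
We show by induction on $|A|$ that
\begin{equation}\label{moment}
\int V_{A,s}^p\le(ep)^{p|A|}\int Z.
\end{equation}
On each rectangle $S$ of generation $s$ we have
$V_{\emptyset,s}=\mu[S]\le1$. Also $\int V_{\emptyset,s}\le\int Z$, so
\eqref{moment} holds for $A=\emptyset$.

The inductive step is Garsia's argument for increasing processes
\cite{G}. Fix $j\in A$, and write $V=V_{A,s}=\sum_kY_k$, where $Y_k$
collects the terms with $t_j=k$. Let $s^k\in G$ be $s$ with its $j$th
entry replaced by $k$. Then
\[
E^j_kY_l=Y_l\quad(l\le k),\qquad
E^j_k\sum_{l\ge k}Y_l=V_{A\setminus\{j\},s^k}.
\]
With $\Sigma_k=\sum_{l\le k}Y_l$, we have
\[
V^p\le p\sum_kY_k\Sigma_k^{p-1}
=p\sum_k(\Sigma_k^{p-1}-\Sigma_{k-1}^{p-1})\sum_{l\ge k}Y_l.
\]
On integrating, the last inner sum can be replaced by its average
$E_k^j$, which gives
$\int V^p\le p\int V^{p-1}\max_kV_{A\setminus\{j\},s^k}$. There are $L$
values of $k$, and $L^{1/p}=e$. So H\"older's inequality yields
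$\|V\|_p\le ep\max_k\|V_{A\setminus\{j\},s^k}\|_p$, proving
\eqref{moment}.

For any $s$ and $t$, the sets $\{j:t_j<s_j\}$ and $\{j:s_j<t_j\}$ are
disjoint, so one of them has at most $\kappa$ elements. Since
$E^j_{s_j}w_s=w_s$ for all $j$, it follows that
\[
\int Z^2=\sum_{s,t}\int w_sw_t
\le2\sum_{|A|=\kappa}\sum_{s\in G}\int w_sV_{A,s}.
\]
Let $\lambda=e^d(ep)^\kappa$. As $w_s\le1$, we have
$w_sV_{A,s}\le\lambda w_s+\lambda^{1-p}V_{A,s}^p$. By \eqref{moment},
for $|A|=\kappa$,
\[
\sum_{s\in G}\int w_sV_{A,s}\le\lambda(1+L^de^{-dp})\int Z
=2\lambda\int Z.
\]
This proves \eqref{second} in the present case.

\smallskip\noindent\emph{Step 2.} In general, partition $\Z_+^d$ into
such cubes, and write $Z=\sum_GZ_G$ accordingly. Pairs of equal or
neighboring cubes contribute at most $3^d\sum_G\int Z_G^2$ to
$\int Z^2$, and Step 1 applies to each term. For any other pair of
rectangles $R,R'$, the generations differ by at least $L$ in some
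coordinate, so $|R\cap R'|\le2^{-L/2}(|R||R'|)^{1/2}$. Since
$\mu_R\le|R|$, these pairs contribute at most
\[
2^{-L/2}\Bigl(\sum_R\mu_R^{1/2}\Bigr)^2
\le2^{-L/2}M\sum_R\mu_R\le\int Z.\qedhere
\]
\end{proof}

\section{Singular Numbers and the Best Constant in the Nehari Inequality}

The singular numbers of a bounded operator $T$ are
\[
s_r(T)=\inf\{\|T-F\|:\ \operatorname{rank}F\le r\}.
\]
On the circle, $s_0(H_b)$ alone determines $\|b\|_*$. For $d>1$ we show
that a very sparse subsequence of the singular numbers controls it.

It is known that $\Rec(\mu^b)\le C\|H_b\|^2$; see \cite{FS} for $d=2$.
The next lemma says that the norm can be replaced by $s_r(H_b)$, up to a
small error, after discarding polynomially many rectangles.

\begin{lemma}\label{remove}
Let $\|H_b\|\le1$, and fix a grid. Then $\Rec(\mu^b)\le C$. Moreover,
for every integer $r\ge2$ there is a family $\mathcal E$ of at most
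$r^C$ rectangles such that the restriction $\mu'$ of $\mu^b$ to the
complement of $\mathcal E$ satisfies
\[
\Rec(\mu')\le C\bigl(s_r(H_b)+1/r\bigr)^2.
\]
\end{lemma}

\begin{proof}
For a dyadic arc $I$ with center $x_I$, put
\[
\zeta_I=(1-|I|)e^{ix_I},\qquad
k_I(z)=\frac{(1-|\zeta_I|^2)^{1/2}}{1-\zeta_Iz}.
\]
For a rectangle $S$, let $k_S$ be the tensor product of the unit vectors
$k_I$ associated with its sides. We claim that
\begin{equation}\label{test}
\mu^b[S]\le C\|H_bk_S\|_2^2.
\end{equation}
Let first $d=1$. If $I=\T$, then $H_bk_I=b$ and $\mu^b[I]=\|b\|_2^2$.
Otherwise write $\zeta=\zeta_I$. The backward shift of $H_bk_I$ is
$(1-|\zeta|^2)^{1/2}(b(z)-b(\zeta))/(z-\zeta)$, so
\[
\|H_bk_I\|_2^2\ge\int|b-b(\zeta)|^2\frac{1-|\zeta|^2}{|z-\zeta|^2}
\ge\frac c{|I|}\int_I|b-b(\zeta)|^2\ge c\,\mu^b[I].
\]
For $d=1$, both sides of \eqref{test} are bounded nonnegative quadratic
forms in $b\in H^2(\T)$. For $d>1$ they are the tensor products of these
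forms, and tensor products preserve the order of nonnegative forms. This
proves \eqref{test}, and with it the first assertion.

From the formula for $k_I$,
\[
|\langle k_I,k_J\rangle|\le
\frac{C(|I||J|)^{1/2}}{|I|+|J|+\dist(x_I,x_J)}.
\]
The sum of the cubes of these numbers, over the arcs $J$ with
$|J|=2^l|I|$, is at most $C2^{-|l|/2}$. Hence
$\sum_{S'}|\langle k_S,k_{S'}\rangle|^3\le C$ for every $S$. By
H\"older's inequality and Schur's test, the Gram matrix of any $M$ of
the vectors $k_S$ has norm at most $CM^{2/3}$.

Put $\tau=s_r(H_b)+1/r$, and choose $F$ of rank at most $r$ with
$\|H_b-F\|\le\tau$. Then $\|F\|\le3$, so its Hilbert--Schmidt norm is at
most $3\sqrt r$. Call $S$ \emph{bad} if $\|Fk_S\|_2>1/r$. Summing over
any $M$ bad rectangles,
\[
Mr^{-2}\le\sum\|Fk_S\|_2^2\le CM^{2/3}r.
\]
So there are at most $Cr^9$ bad rectangles. For all other $S$ we have
$\mu^b[S]\le C\tau^2$, by \eqref{test}.

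Choose an integer $L$ with $r^{11}\le2^L<2r^{11}$. Let $\mathcal E$
consist of the rectangles $R$ that lie in some bad $S$ and have each
side longer than $2^{-L}$ times the corresponding side of $S$. There are
at most $Cr^92^{dL}$ of them, as required.

It remains to bound $\mu'[S]$ for bad $S$. For each $j$, cut $S$ into
$2^L$ slices $S'$ by dividing its $j$th side into equal parts. Every
$R\subset S$ outside $\mathcal E$ lies in one of these $d2^L$ slices, of
which at most $Cr^9$ are bad. Therefore
\[
\mu'[S]\le2^{-L}\sum_{S'}\mu^b[S']\le C(\tau^2+r^92^{-L})\le C\tau^2.
\qedhere
\]
\end{proof}

\begin{theorem}\label{sing}
Let $d>1$ and $r_k=2^{2^{2^k}}$. For every bounded little Hankel
operator $H_b$ on $H^2(\T^d)$,
\[
\|b\|_*^2\le C\Bigl(\|H_b\|^2+
\sum_{k\ge0}2^{\kappa k}s_{r_k}(H_b)^2\Bigr).
\]
\end{theorem}

\begin{proof}
We may assume that $\|H_b\|=1$ and that the series converges. Then
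$\tau_k=s_{r_k}(H_b)+1/r_k$ tends to $0$. Fix a grid, and let
$\mathcal E_k$ be the family given by Lemma \ref{remove} for $r=r_k$.
Since $\tau_k\to0$, $\mu^b$ vanishes outside $\bigcup_k\mathcal E_k$.
Hence $\mu^b=\sum_k\mu^{(k)}$, where $\mu^{(k)}$ is its restriction to
$\mathcal E_k\setminus\bigcup_{l<k}\mathcal E_l$. We have
$\Rec(\mu^{(0)})\le C$ and $\Rec(\mu^{(k+1)})\le C\tau_k^2$, and
$\mu^{(k)}$ is supported on at most $r_k^C$ rectangles. By Proposition
\ref{count},
\[
\Car(\mu^b)\le\sum_k\Car(\mu^{(k)})\le C+C\sum_k2^{\kappa k}\tau_k^2.
\]
This bound does not depend on the grid, and Lemma \ref{dual} completes
the proof.
\end{proof}

Together with the polynomials of Section 1, this gives sharp results in
every dimension.

\begin{theorem}\label{sharp}
Let $d>1$ and $\kappa=\lfloor d/2\rfloor$.
\begin{enumerate}
\item[\normalfont(a)] For $N\ge16$,
\[
\sup\frac{\|b\|_*}{\|H_b\|}\asymp(\log\log N)^{\kappa/2},
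\]
whether the supremum is taken over the polynomials $b\ne0$ of degree at
most $N$ in each variable, or over all $b\neq0$ for which $H_b$ has rank
at most $N$.
\item[\normalfont(b)] For $2\le p<\infty$, the best constant $C_p$ in
$\|b\|_*\le C_p\|H_b\|_{S^p}$ satisfies $C_p\asymp(\log p)^{\kappa/2}$.
\item[\normalfont(c)] If $s_r(H_b)=O((\log\log r)^{-\theta})$ for some
$\theta>\kappa/2$, then $H_b$ has a bounded symbol. If $\sigma_r$
decreases to $0$ and
$\limsup_{r\to\infty}\sigma_r(\log\log r)^{\kappa/2}=\infty$, then some
$H_b$ with $s_r(H_b)=O(\sigma_r)$ has no bounded symbol.
\end{enumerate}
\end{theorem}

\begin{proof}
The positive statements follow from Theorem \ref{sing}. If the rank is
at most $N$, only the terms with $2^k<\log_2\log_2N$ are present, and
degree at most $N$ implies rank at most $(N+1)^d$. For (b), we use
$s_r(H_b)\le r^{-1/p}\|H_b\|_{S^p}$ and
$\sum_k2^{\kappa k}r_k^{-2/p}\le C(\log p)^\kappa$. In (c), the terms of
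the series are $O(2^{(\kappa-2\theta)k})$.

For the converse statements, let
$g_K(z)=\prod_{j=1}^\kappa b_K(z_{2j-1},z_{2j})$. The operator $H_{g_K}$
is a tensor power of $H_{b_K}$, with an extra factor of rank one and
norm one if $d$ is odd. By Theorem \ref{poly},
\begin{equation}\label{tensor}
\|H_{g_K}\|\le70^\kappa,\qquad
\|g_K\|_*\ge\frac{\|g_K\|_2^2}{\|g_K\|_1}\ge6^{-\kappa}K^{\kappa/2}.
\end{equation}
Its degree and its rank are at most $M_K=(N_K+1)^d$, and
$\log\log M_{K+1}\le CK$. Taking the largest $K$ with $M_K\le N$ proves
(a); if there is no such $K$, it suffices to take $b=1$. Part (b)
follows from (a) with $N=\lceil4^p\rceil$, because an operator $T$ of
rank at most $N$ then has $\|T\|_{S^p}\le5\|T\|$.

In (c), the hypothesis and the monotonicity of $\sigma_r$ give
$\limsup_K\sigma_{M_K}K^{\kappa/2}=\infty$. Choose an increasing
sequence $K_k$ so that the $g_{K_k}$ have disjoint spectra, and so that
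$a_k=\sigma_{M_{K_k}}$ satisfies $a_{k+1}\le a_k/2$ and
$a_kK_k^{\kappa/2}\to\infty$. Let $b=\sum_ka_kg_{K_k}$. Testing against
$g_{K_k}$ and using \eqref{tensor}, we get $\|b\|_*=\infty$. The sum of
the first $k-1$ terms has degree at most $N_{K_{k-1}}$. So for
$M_{K_{k-1}}\le r<M_{K_k}$,
\[
s_r(H_b)\le70^\kappa\sum_{l\ge k}a_l\le Ca_k\le C\sigma_r.\qedhere
\]
\end{proof}

\begin{remark}
Part (c) leaves undecided the endpoint $\theta=\kappa/2$.
\end{remark}

\section{Weak Factorization, Commutators and Carleson Measures}

We close with three facts of the one-variable theory that do not extend
to the torus.

The weak product $H^2\odot H^2$ consists of the sums $\sum f_kg_k$, with
$f_k,g_k\in H^2$ and $\sum\|f_k\|_2\|g_k\|_2<\infty$. With the infimum
of the latter sums as its norm $\|\cdot\|_\odot$, it is a Banach space
continuously contained in $H^1$. For $d=1$ it is all of $H^1$.

\begin{corollary}
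For $d>1$, the space $H^2\odot H^2$ does not contain $H^p(\T^d)$ for any
$1\le p<2$.
\end{corollary}

\begin{proof}
Regard $b_K$ as a function on $\T^d$. Since
$\frac12\le\langle b_K,b_K\rangle\le70\|b_K\|_\odot$, the norms
$\|b_K\|_\odot$ are bounded below. On the other hand, by H\"older's
inequality,
\begin{equation}\label{pnorm}
\|b_K\|_p\le(3K^{-1/2})^{2/p-1}\longrightarrow0.
\end{equation}
By the closed graph theorem, the inclusion is impossible.
\end{proof}

On the circle, $\phi\in\mathrm{BMO}$ exactly when the multiplication
$M_\phi$ has a bounded commutator with the Hilbert transform. Let
$\mathcal H_j=-i(P_j-P_{-j})$ be the Hilbert transform in $x_j$.

\begin{corollary}
For $d>1$ there is a function $\phi\in L^2(\T^d)$, lying in no $L^p$
with $p>2$ and hence outside product {\rm BMO}, for which
$[\dots[[M_\phi,\mathcal H_1],\mathcal H_2],\dots,\mathcal H_d]$ extends
from the trigonometric polynomials to a compact operator on $L^2(\T^d)$.
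\end{corollary}

\begin{proof}
Take the function $\phi$ from the proof of Theorem \ref{main}(c), for
the little Hankel operators and $\Phi(t)=t^2\log(e+t)$. It is
antianalytic in each variable, so $P_jM_\phi P_{-j}=0$ and
$[M_\phi,P_j]=P_{-j}M_\phi P_j$. The iterated commutator is therefore
$(-2i)^d\,\Gamma_\phi P$.
\end{proof}

A positive measure $\nu$ in $\D^d$ is a \emph{Carleson measure for
$H^p$} if the inclusion of $H^p$ in $L^p(\nu)$ is bounded. In the disk
this property does not depend on $p$, and it is unchanged if harmonic
functions replace analytic ones and $p>1$. In the bidisk, Chang
\cite{Ch} characterized the measures for which the Poisson integral maps
$L^p(\T^2)$ into $L^p(\nu)$, $1<p<\infty$, by a condition on open sets
that does not involve $p$.

\begin{corollary}
There is a Carleson measure for $H^2(\D^2)$ that is not a Carleson
measure for $H^p(\D^2)$ for any $1\le p<2$. In particular, it does not
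satisfy Chang's condition.
\end{corollary}

\begin{proof}
In the notation of Section 1, let
$\rho_\ell(z)=(e^{-1/(Dm_\ell)}z_1,\,e^{-1/(Dn_\ell)}z_2)$, and define a
probability measure $\nu_K$ in $\D^2$ by
\[
\int F\,d\nu_K=\sum_\ell\int_{\T^2}X_\ell\cdot(F\circ\rho_\ell).
\]
On $H^2$, the map $f\mapsto f\circ\rho_\ell-\Pi_\ell f$ is a Fourier
multiplier of modulus at most
$\delta(m/(Dm_\ell))+\delta(n/(Dn_\ell))$, where
\[
\delta(t)=|e^{-t}-1_{[0,5]}(t)|\le\min(t,5/t).
\]
The $m_\ell$ are distinct powers of $q$, and so are the $n_\ell$. Hence
$\sum_\ell\|f\circ\rho_\ell-\Pi_\ell f\|_2^2\le C\|f\|_2^2$. As
$X_\ell\le1$, Proposition \ref{imbed} gives
$\int|f|^2d\nu_K\le C\|f\|_2^2$, uniformly in $K$. Thus
\[
\nu=\sum_{k\ge1}2^{-k}\nu_{K_k},\qquad K_k=2^{k^2},
\]
is a Carleson measure for $H^2$.

The functions $\beta_\ell$ of \eqref{defb} have disjoint spectra, and on
the spectrum of $\beta_\ell$ composition with $\rho_\ell$ multiplies the
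coefficients by at least $e^{-10}$. Since $|\beta_\ell|=X_\ell$,
\[
\int|b_K|\,d\nu_K\ge\sum_\ell
|\langle b_K\circ\rho_\ell,\beta_\ell\rangle|
\ge e^{-10}\sum_\ell\|\beta_\ell\|_2^2\ge\tfrac12e^{-10}.
\]
So $\|b_{K_k}\|_{L^p(\nu)}\ge c\,2^{-k}$. By \eqref{pnorm},
$2^k\|b_{K_k}\|_p\to0$ for $1\le p<2$, and $\nu$ is not a Carleson
measure for $H^p$.
\end{proof}

\end{document}
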